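# Coarse Diameter and Supports of Convex Polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a doubly logarithmic factor in the exponent, how many large changes of facets an edge path in a convex polytope can be forced to make. At this scale the quasi-polynomial bound of Kalai and Kleitman is nearly sharp for convex polytopes.

## 1. Introduction and Statement of Results

The diameter of a polytope is the largest distance between two vertices of its 1-skeleton. For special families it can be computed exactly, as Gao, Krakoff and Yang [GKY] did for Gelfand-Tsetlin polytopes. In general it can exceed the Hirsch bound [San1]. Kalai and Kleitman [KK] bounded it by $n^{O(\log n)}$ for polytopes with $n$ facets, and their exponent was refined in [Tod], [Suk] and [LGY].

Their argument uses only the connectivity of the graphs of faces. Its limits have therefore been studied in abstract set systems [EHRR], [San2], and it is natural to hope that convexity would improve it. This paper shows that convexity gives almost no improvement when only large changes of the set of facets are counted.

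We use the following terms:

- Let $P$ have $n$ facets, and let $0<\varepsilon<1/2$. Two vertices are *$\varepsilon$-close* if at most $\varepsilon n$ facets contain exactly one of them.
- The *$\varepsilon$-length* of an edge path is the least number of consecutive blocks into which its sequence of vertices can be cut so that the vertices of each block are pairwise $\varepsilon$-close.
- The *$\varepsilon$-diameter* of $P$ is the maximum, over pairs of vertices, of the least $\varepsilon$-length of a path joining them.
- $D(\varepsilon)$ is the supremum of the $\varepsilon$-diameters of all convex polytopes, in all dimensions.

Logarithms are natural, and $c,C$ denote positive absolute constants.

**Theorem 1.1 (Coarse Diameter).** *For all sufficiently small $\varepsilon>0$,*
$$\exp\left(c\,\frac{\log^2(1/\varepsilon)}{\log\log(1/\varepsilon)}\right)\le D(\varepsilon)\le\exp\left(C\log^2(1/\varepsilon)\right).$$

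For $\varepsilon<1/n$, the $\varepsilon$-diameter is the diameter plus one. So the upper bound is a scale-free form of the Kalai-Kleitman theorem. The main result is the lower bound.

The *support* of a point is its set of nonzero coordinates. The vertices of a polytope $\{x\in\mathbb R^n_{\ge0}:Ax=b\}$ have distinct supports. The polynomial Hirsch conjecture says that any two of them are joined by a path with polynomially many supports. Our second result concerns arbitrary polytopes in the orthant.

**Theorem 1.2 (Supports).** *For all sufficiently large $n$ there is a convex polytope in $\mathbb R^n_{\ge0}$ with two vertices such that every edge path between them visits vertices with at least*
$$n^{\,c\sqrt{\log\log n/\log\log\log n}}$$
*different supports.*

**Example 1.3.** A polygon with at least $4/\varepsilon$ edges has $\varepsilon$-diameter $1$. The $d$-cube has $\varepsilon$-diameter $\lceil (d+1)/(\lfloor\varepsilon d\rfloor+1)\rceil$, which is about $1/\varepsilon$ for large $d$.

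We do not improve lower bounds for the ordinary diameter. Our polytopes have very many facets, and we do not obtain simple ones. We also leave open whether the factor $\log\log(1/\varepsilon)$ can be removed.

A work entitled *Superpolynomial graph diameter of simple polytopes* is cited in [USO]. We have not been able to consult it and use nothing from it. If it proves what its title says, then superpolynomial growth in both theorems follows from it, at a rate unknown to us. To recover Theorem 1.1 by taking $\varepsilon<1/n$, however, one would need polytopes of diameter $n^{c\log n/\log\log n}$, nearly the Kalai-Kleitman bound itself.

Two ingredients of the proofs have antecedents. Letting one pool of symbols shrink while another grows is an idea from [EHRR]. Turning order conditions into convexity by exponentiating coordinates is familiar from Scarf complexes [BPS].

In Section 2 we introduce *threshold systems*, our combinatorial model, and realize them by polytopes. In Section 3 we construct long systems. Theorem 1.1 is proved in Section 4, and Theorem 1.2 in Section 5.

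## 2. Preliminaries

### 2.1. Threshold Systems

Fix a finite set $V$ and an even *height* $h\ge2$. A *state* is a vector $x\in\{0,\dots,h\}^V$, and states are ordered coordinatewise. The *level sets* of $x$ are $X_r=\{v:x(v)\ge r\}$ for $1\le r\le h$. We write $\operatorname{top}x=X_h$.

A *rule* is a condition on states that holds for $0$ and is preserved when a state decreases. It is *odd* if it depends only on the $X_r$ with $r$ odd, and *even* if it depends only on those with $r$ even.

**Definition 2.1 (Threshold System).** A *system* consists of a finite totally ordered set of *times* and a finite list of odd and even rules. Each odd rule is in force on an initial interval of times, and each even rule on a final interval. The *length* of the system is the number of times. A state is *feasible at time $t$* if it obeys all rules in force at $t$. We denote the set of such states by $D_t$.

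We will often substitute one system into another. Suppose that $x\mapsto e(x)$ preserves order and sends $0$ to $0$. Suppose also that the $r$th level set of $e(x)$ depends only on the level sets of $x$ having the parity of $r$. Then a rule imposed on $e(x)$ is a rule on $x$ of the same parity. We call such maps *admissible*.

**Definition 2.2 (Separation).** Let $\mu$ be a probability measure on $V$ and let $\gamma>0$. A system is *$\gamma$-separated* if
$$\mu(\operatorname{top}x\setminus\operatorname{top}x')\ge\gamma$$
whenever $x$ is a maximal element of $D_t$ and $x'\in D_{t'}$ with $t'\ne t$.

### 2.2. From Systems to Polytopes

Let $W$ be the disjoint union of two copies of $V$, and let $\nu$ be the measure equal to $\mu/2$ on each copy. For $z\in\mathbb R^W\times\mathbb R$, put $O(z)=\{v\in W:z_v=0\}$.

**Proposition 2.3.** *Suppose that $(V,\mu)$ carries a $\gamma$-separated system of length $g\ge2$. Then there is a polytope $P\subset\mathbb R^W_{\ge0}\times[1,g]$, on which no coordinate vanishes identically, with the following property. For two of its vertices, every edge path between them contains vertices $z_1,\dots,z_g$ with*
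$$\nu\big(O(z_t)\setminus O(z_{t'})\big)\ge\gamma/2\qquad(t\ne t').$$

*Proof.* Number the times $1,\dots,g$ and put $M=2^{2g+1}$. For a state $x$, define $p_t(x)\in\mathbb R^V$ by
$$p_t(x)_v=\begin{cases}0&\text{if }x(v)=h,\\ M^{-x(v)}2^{-t}&\text{if }x(v)<h\text{ is even},\\ M^{-x(v)}2^{t}&\text{if }x(v)\text{ is odd}.\end{cases}$$
This is strictly decreasing in $x(v)$. Let
$$Y_t=\operatorname{conv}p_t(D_t)+\mathbb R^V_{\ge0}.$$
Every vertex of $Y_t$ has the form $p_t(x)$ with $x$ maximal in $D_t$.

We claim that $\frac12(Y_{t-1}+Y_{t+1})\subseteq Y_t$ for $1<t<g$. Take $a\in D_{t-1}$ and $b\in D_{t+1}$. Form $a^+$ by adding $1$ to the odd entries of $a$. Form $b^+$ by adding $1$ to the even entries of $b$ that are less than $h$. The definition of $p_t$ and the choice of $M$ give
$$p_t(a^+)\le\tfrac12p_{t-1}(a),\qquad p_t(b^+)\le\tfrac12p_{t+1}(b).$$

The state $a^+$ has the same odd level sets as $a$, so it obeys the odd rules in force at $t$. Similarly, $b^+$ obeys the even rules in force at $t$. Hence $x=\min(a^+,b^+)$ lies in $D_t$, and
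$$p_t(x)=\max\big(p_t(a^+),p_t(b^+)\big)\le\tfrac12\big(p_{t-1}(a)+p_{t+1}(b)\big).$$
This proves the claim.

By the claim, the minimum of any nonnegative linear functional on $Y_t$ is a convex sequence in $t$. Therefore the polyhedron $Y=\operatorname{conv}\bigcup_t(Y_t\times\{t\})$ has slice exactly $Y_t$ at each integer $t\in[1,g]$. For large $R$, let
$$P=\Big\{(p,p',t):(p,t)\in Y,\ (p',t)\in Y,\ \sum_v(p_v+p'_v)\le R\Big\}.$$
This is a polytope on which no coordinate vanishes identically. Choose a vertex with last coordinate $1$ and a vertex with last coordinate $g$, and consider any edge path from the first to the second.

For an integer $t$, let $z_t$ be the first point of the path with last coordinate $t$. It is a vertex of $P$ or an interior point of an edge on which the last coordinate is not constant. In either case it is a vertex of the slice of $P$ at $t$. That slice is $Y_t\times Y_t$ cut by one halfspace, so $z_t$ lies on a vertex or an edge of $Y_t\times Y_t$. Thus one of its two halves is a vertex $p_t(x)$ of $Y_t$, with $x$ maximal in $D_t$.

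Let $z\in P$ have last coordinate different from $t$. Write the corresponding half of $z$ as a convex combination of points $p_{t'}(x')$ plus a nonnegative vector. Some $t'\ne t$ occurs with positive weight, so the zero set of this half lies in $\operatorname{top}x'$ for some $x'\in D_{t'}$. Separation gives
$$\nu\big(O(z_t)\setminus O(z)\big)\ge\gamma/2.$$
Zero sets are constant on the interior of an edge. Hence $z_t$ cannot be interior to its edge, and so it is a vertex of the path. $\square$

## 3. Clocks

In this section we build long systems in which every feasible state has room to grow on a prescribed set. All probability spaces are finite, and their points have positive measure.

**Definition 3.1 (Clock).** A *$(\delta,\beta)$-clock* is a system on a probability space $(\Omega,\mu)$ together with a finite family of nonempty sets $N\subseteq\Omega$, called *cores*. Each core has a time $t(N)$. For every time $t$ and every $x\in D_t$ we require:

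**(C1)** $\mu(\operatorname{top}x)\le\delta$.

**(C2)** There are a core $N$ with $t(N)=t$ and a state $x'\ge x$ in $D_t$ such that $\mu(\operatorname{top}x'\mid N)\ge1-\beta$, and $\mu(\operatorname{top}x'\mid N')\le\beta$ for every other core $N'$ that meets $N$.

We will multiply the length of a clock by $K$ while shrinking its cores only by a power of $\log K$.

### 3.1. The Four-Cycle

Odd rules persist into the past and even rules into the future. To run many clocks in succession, we must be able to switch off both kinds. Four copies of a clock make this possible.

Fix a $(\delta,\beta)$-clock of height $h$ on $(\Omega,\mu)$, and put $H=h+6$. For $f\in\{0,\dots,H\}^\Omega$ let
$$\bar f=\min\big(h,\max(0,f-4)\big).$$
We index four *pools* by $k\in\mathbb Z/4\mathbb Z$. Put $r_k=1$ for odd $k$ and $r_k=2$ for even $k$. On quadruples $e=(e^0,e^1,e^2,e^3)$ of such vectors, impose the following rules.

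**(F1)** For each $k$ and each odd rule of the clock: if $\max e^{k-1}\ge1$, then $\bar e^k$ obeys that rule. For each even rule, impose the same with the hypothesis $\max e^{k-1}\ge2$. These are in force when the original rule is.

**(F2)** Call pool $k$ *big* if $\max e^k\ge r_k+2$. At all times, pools $k$ and $k+2$ are not both big.

**(F3)** At all times, $\mu\{e^k\ge h+4+r_k\}\le\delta$ for each $k$.

The rules (F2) and (F3) have the parity of $k$. Note that (F3) implies $\mu\{e^k=H\}\le\delta$.

**Lemma 3.2.**

(a) *If $e^1=e^3=0$, then $e$ obeys all the odd rules. If $e^0,e^2\le1$, then $e$ obeys all the even rules.*

(b) *If $e$ is feasible at time $\tau$, then there is a pool $k$ with $\bar e^k\in D_\tau$ such that $e$ stays feasible when $e^k$ is replaced by any $f$ with $\bar f\in D_\tau$.*

*Proof.* Each rule (F1) involves one odd pool and one even pool. Under the relevant assumption of (a), either its hypothesis fails or $\bar e^k=0$. The claims for (F2) and (F3) are immediate.

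For (b), rule (F2) lets us choose $k$ so that the set of big pools is $\varnothing$, $\{k-1\}$ or $\{k-1,k\}$. If $k$ is big, then so is $k-1$, and (F1) gives $\bar e^k\in D_\tau$. Otherwise $\bar e^k=0$.

Now replace $e^k$ by $f$. The rules (F1) for pool $k$ hold because $\bar f\in D_\tau$. Those for pool $k+1$ hold because that pool is not big, so $\bar e^{k+1}=0$. Rule (F2) holds because pool $k+2$ is not big. Rule (F3) follows from (C1) for $\bar f$. $\square$

### 3.2. Multiplying the Length

From now on $K$ is a sufficiently large integer, and
$$\delta=K^{-4},\qquad\kappa=K^{-2},\qquad\rho=(\log K)^{-3}.$$

**Proposition 3.3.** *Suppose that $\Omega$ carries a $(\delta,\beta)$-clock of length $g$ whose cores all have measure $\sigma$. Then there is a $(\delta,\beta+1/\log K)$-clock of length $Kg$ on a space with $4(|\Omega|+1)^K$ points. It has $4K$ times as many cores, each of measure $\rho\sigma/4$.*

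*Proof.* **The system.** Adjoin a point $*$ of measure $1-\rho$ to $\Omega$, and give $\Omega$ the measure $\rho\mu$. The new space consists of four pools of equal weight, each a copy of $(\Omega\cup\{*\})^K$.

Within a pool, write $\Pr$ for the product measure and $\omega=(\omega_1,\dots,\omega_K)$ for a point. Level sets are taken within the pool under discussion. For a set $X$, let $\operatorname{sh}_i(X)$ be the measure of its projection to the coordinates $i+1,\dots,K$. In particular, $\operatorname{sh}_0=\Pr$, and $\operatorname{sh}_K(X)=1$ for nonempty $X$. Put
$$b_i=(K-i)\delta,\qquad l_i=(K-i)H,\qquad u_i=KH+2+(K-i)H.$$
The new height is $h'=2KH+2$.

Given a state $x$, a pool $k$, an index $1\le i\le K$ and $\xi\in\Omega$, let $e^k_i(\xi)$ be the largest $r\in\{1,\dots,H\}$ such that
$$\operatorname{sh}_i\big(X_{l_i+r}\cap\{\omega_i=\xi\}\big)>b_i\qquad\text{or}\qquad\Pr\big(X_{u_i+r}\mid\omega_i=\xi\big)>\delta.\tag{3.1}$$
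Let it be $0$ if there is no such $r$. Since $l_i$ and $u_i$ are even, the map $x\mapsto e^k_i$ is admissible.

The new times are the pairs $(j,\tau)$, ordered lexicographically, where $1\le j\le K$ and $\tau$ is an old time. We call $j$ the *phase*. The *active index* of pool $k$ in phase $j$ is
$$a_k(j)=\begin{cases}j&\text{for even }k,\\K+1-j&\text{for odd }k.\end{cases}$$
We impose four kinds of rules.

**(T1)** For each $j$, the quadruple $(e^k_{a_k(j)})_k$ obeys (F1)–(F3). An odd rule in force until $\tau$ is now in force until $(j,\tau)$. An even rule in force from $\tau$ is now in force from $(j,\tau)$.

**(T2)** $e^k_i<r_k$, in the phases $j$ with $a_k(j)>i$.

**(T3)** In pool $k$, $\operatorname{sh}_i(X_{l_i+r_k}\cap\{\omega_i=*\})\le b_i$, in the phases with $a_k(j)\ge i$.

**(T4)** In pool $k$, the set $Y=X_{KH+3-r_k}$ satisfies $\Pr(Y\mid\omega_{i+1},\dots,\omega_K)\le\kappa$ everywhere, in the phases with $a_k(j)\le i$.

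Rules (T2) and (T3) have the parity of $k$, and (T4) has the opposite parity. Since $a_k$ increases for even $k$ and decreases for odd $k$, this is a system.

By Lemma 3.2(a), in phase $j$ the rules (T2) imply all the rules (T1) of other phases that are in force.

**Size estimates.** Fix a state $x$ feasible at $(j,\tau)$ and a pool $k$, and put $a=a_k(j)$. The set $\{e_a^k=H\}$ has $\mu$-measure at most $\delta$. For every other value $\xi$ of $\omega_a$, including $*$, either (3.1) or (T3) gives
$$\operatorname{sh}_a\big(X_{l_a+H}\cap\{\omega_a=\xi\}\big)\le b_a.$$
Therefore
$$\operatorname{sh}_{a-1}(X_{l_a+H})\le b_a+\delta=b_{a-1}.\tag{3.2}$$
For $i<a$ we have $l_i\ge l_a+H$, and so
$$\operatorname{sh}_i(X_{l_i+1})\le b_{a-1}\le b_i.\tag{3.3}$$
The proofs of (3.2) and (3.3) used only (F3) for $e_a^k$ and (T3) for $i=a$.

Let $Z=X_{u_a+H}$. Then
$$X_{h'}\subseteq Z\subseteq Y\subseteq X_{l_a+H},$$
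so (3.2) gives $\Pr(Y)\le K\delta$.

The part of $Z$ where $\omega_a\in\Omega$ has measure at most $2\rho\delta$, by (F3) and the second condition of (3.1). The part where $\omega_a=*$ has measure at most $\kappa b_a\le\delta/K$, by (T3) and (T4). Hence
$$\Pr(Z)\le3\rho\delta.\tag{3.4}$$
This holds in each pool, which proves (C1).

**The sets to avoid.** Now choose $k$ by applying Lemma 3.2(b) to the quadruple of phase $j$. Let $B$ be the set of tuples $(\omega_{a+1},\dots,\omega_K)$ on which the conditional probability of $Y$ exceeds $\kappa/2$. By Markov's inequality,
$$\Pr(B)\le2K\delta/\kappa=2/K.$$
For $i<a$, let
$$B_i=\{\xi\in\Omega:\Pr(Z\mid\omega_i=\xi)>\delta/2\}.$$
Let $S$ count the indices $i<a$ with $\omega_i\in B_i$, and put $s=\mathbb ES$. We claim that
$$s\le60\rho\log K.\tag{3.5}$$

We may assume $Z\ne\varnothing$. The definition of $B_i$ gives $\mathbb E[S\mathbf 1_Z]\ge s\delta/2$. Independence of the coordinates gives $\mathbb E\exp(S)\le\exp(2s)$. By Jensen's inequality,
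$$\mathbb E[S\mid Z]\le2s+\log\frac1{\Pr(Z)}.$$
The function $m\log(1/m)$ increases for $0<m<1/3$. So (3.4) yields
$$s\delta/2\le3\rho\delta\,(2s+5\log K),$$
which implies (3.5) for large $K$.

**Raising the state.** Apply (C2) of the old clock to $\bar e^k_a$, obtaining a core $N$ and a state $e'\ge\bar e_a^k$ in $D_\tau$. Put $R=N\cap\operatorname{top}e'$, so that $\mu(R)\le\delta$. Obtain $x'$ from $x$ by raising to $h'$ its entries on the following subset of pool $k$:
$$R'=\{\omega:\omega_a\in R,\ \ (\omega_{a+1},\dots,\omega_K)\notin B,\ \ \omega_i\notin B_i\text{ for all }i<a\}.$$
We check that $x'$ is feasible at $(j,\tau)$.

- *Rules (T1) of phase $j$.* The new value $f$ of $e^k_a$ differs from the old one only on $R$. So $\bar f\le e'$, and Lemma 3.2(b) applies.
- *Rules (T3).* The rule with $i=a$ is unaffected. Hence (3.3) holds for $x'$, and it gives the rules with $i<a$.
- *Rules (T2).* Let $i<a$. The first condition of (3.1) fails by (3.3). For the second, recall that $X_{u_i+r_k}\subseteq Z$. Nothing changes where $\omega_i\in B_i$. For any other value of $\omega_i$ in $\Omega$, the new conditional probability is at most $\delta/2+\rho\delta\le\delta$.
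- *Rules (T4).* Let $i=a$. Nothing changes over $B$, and elsewhere the new conditional probability is at most $\kappa/2+\rho\delta\le\kappa$. The rules with $i>a$ follow by averaging.

The other pools are unchanged, and the rules (T1) of other phases follow from (T2). So $x'$ is feasible.

**The cores.** For each pool $k$, phase $j$ and old core $N$, declare the subset $\{\omega_{a_k(j)}\in N\}$ of pool $k$ to be a core with time $(j,t(N))$. It has measure $\rho\sigma/4$.

For the $k$, $j$ and $N$ chosen above, independence and (3.5) show that $R'$ fills a proportion at least
$$1-\beta-\frac2K-60\rho\log K\ \ge\ 1-\beta-\frac1{\log K}$$
of this core.

Any other core meeting it lies in pool $k$ and has the form $\{\omega_i\in N'\}$ for an old core $N'$. We bound the proportion of it that lies in $\operatorname{top}x'$.

- If $i>a$, the proportion is at most $\kappa$, by (T4).
- If $i<a$, it is at most $\delta$, by (T2).
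- If $i=a$, then $N'$ is another old core meeting $N$. For $\xi\notin\operatorname{top}e'$ we have $f(\xi)<H$, and hence $\Pr(\operatorname{top}x'\mid\omega_a=\xi)\le\delta$. So the proportion is at most $\beta+\delta$.

This proves (C2). $\square$

**Proposition 3.4.** *Let $K$ be sufficiently large and let $L=\lfloor\log K/\log\log K\rfloor$. There is a $(K^{-4},1/10)$-clock of length $K^L$ with $(4K)^L$ cores, all of the same measure $\sigma\ge K^{-8}$. Its underlying space satisfies*
$$\log\log|\Omega|\le(1+o(1))L\log K.$$

*Proof.* Begin with $\Omega=\{0,1\}$ and $\mu(\{1\})=\delta$. Take height $2$, a single time, the single rule $x(0)=0$ and the single core $\{1\}$. This is a $(\delta,0)$-clock.

Apply Proposition 3.3 a total of $L$ times. The final value of $\beta$ is $L/\log K\le1/10$. The cores have measure
$$\delta(\rho/4)^L\ge K^{-4}(\log K)^{-4L}\ge K^{-8}.$$
Each application multiplies $\log(|\Omega|+1)$ by at most $K+2$, which gives the last estimate. $\square$

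## 4. Coarse Diameter

We first prove the upper bound, by adapting the argument of [KK]. A face *separates* two vertices if it contains exactly one of them.

**Lemma 4.1.** *Fix $n$ faces of a polytope. Any two vertices are joined by an edge path that can be cut into at most $\exp(C\log^2(1/\varepsilon))$ blocks, such that any two vertices of a block are separated by at most $\varepsilon n$ of these faces.*

*Proof.* Fix $n$ and put $\gamma=\varepsilon/2$. Given a family $\mathcal M$ of at most $n$ faces of any polytope, allow a block if any two of its vertices are separated by at most $\gamma(|\mathcal M|+n)$ members of $\mathcal M$.

For real $m\le n$, let $f(m)$ be the least number of blocks that suffices for all polytopes, all pairs of vertices and all families with $|\mathcal M|\le m$. Then $f$ is nondecreasing, and $f(m)=1$ for $m\le\gamma n$.

Let $|\mathcal M|=m>\gamma n$ and $r=f(3m/4)+1$. Suppose that the vertices $y,y'$ cannot be joined with $r$ blocks. We claim that for every $\mathcal S\subseteq\mathcal M$ with $|\mathcal S|\ge m/4$, some vertex reachable from $y$ with $r$ blocks lies in more than $\gamma|\mathcal S|/2$ members of $\mathcal S$.

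To see this, join $y$ to $y'$ using at most $r-1$ blocks for $\mathcal M\setminus\mathcal S$. As long as each vertex lies in at most $\gamma|\mathcal S|/2$ members of $\mathcal S$, these blocks are also allowed for $\mathcal M$. So some vertex of the path exceeds that number. The first such vertex is reached with at most $r$ blocks.

Apply the claim repeatedly to the members not yet covered. We obtain at most $8/\gamma$ vertices, each reachable from $y$ with $r$ blocks, that together meet more than $3m/4$ members of $\mathcal M$. Do the same for $y'$. More than $m/2$ members are met by both collections. So some pair of vertices, one from each collection, shares at least $\gamma^2m/128$ members.

Join this pair inside the intersection of the shared faces, which can then be dropped from $\mathcal M$. This proves
$$f(m)\le2f(3m/4)+2+f\big((1-\gamma^2/128)m\big).$$
Iterating $\lceil40/\gamma^2\rceil$ times gives $f(m)\le200\gamma^{-2}f(3m/4)$. Hence
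$$f(n)\le(200\gamma^{-2})^{\lceil\log_{4/3}(1/\gamma)\rceil}.\qquad\square$$

For the lower bound, we turn a clock into a separated system.

**Lemma 4.2.** *Suppose that $\Omega$ carries a $(\delta,1/10)$-clock whose cores have measure $\sigma$. Then $\Omega$ carries a $(2\sigma/5)$-separated system of the same length.*

*Proof.* Increase the height from $h$ to $h+2$, and impose the old rules on $\min(x,h)$. For each core $N$, add two rules:

- the odd rule $\mu(X_{h+1}\mid N)\le1/2$, in force strictly before $t(N)$;
- the even rule $\mu(X_{h+2}\mid N)\le1/2$, in force strictly after $t(N)$.

Let $x$ be a maximal feasible state at time $t$. Apply (C2) to $\min(x,h)$, obtaining $N$ and $x'$. Raise $x$ to $h+2$ on $N\cap\operatorname{top}x'$.

The old rules still hold. The new rules for $N$ are not in force, and those for cores disjoint from $N$ are unaffected. Those for other cores meeting $N$ hold by (C2), because the new set $X_{h+1}$ lies in $\operatorname{top}x'$.

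By maximality, $x$ was not changed. So $\operatorname{top}x$ contains at least $9/10$ of $N$. At any other time, the top of a feasible state contains at most half of $N$. $\square$

**Lemma 4.3.** *For large $K$ and $\varepsilon<K^{-8}/10$, we have $D(\varepsilon)\ge K^L$, with $L$ as in Proposition 3.4.*

*Proof.* Propositions 3.4 and 2.3 and Lemma 4.2 give a polytope $P$ with two distinguished vertices. Every edge path between them contains $K^L$ vertices whose zero sets differ pairwise in $\nu$-measure at least $\sigma/5$. It remains to turn this measure into a proportion of the facets.

Take a large integer $M$. For each $v\in W$, let $G_v$ be a regular polygon centered at the origin with $m_v=\lceil M\nu(v)\rceil+2$ edges. Define
$$Q=\{(z,(w_v)_{v\in W}):z\in P,\ w_v\in z_vG_v\}.$$
This is a polytope. Since $z_v>0$ on the relative interior of $P$, each edge of each $G_v$ gives its own facet of $Q$. Every other facet comes from a facet of $P$. Thus $Q$ has $n=M+O(1)$ facets as $M\to\infty$.

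Maximizing a linear functional over the fibers of $Q\to P$ gives a linear function of $z$. Hence faces of $Q$ project onto faces of $P$, and edge paths project to edge paths, possibly with repeated vertices.

A vertex of $Q$ lies in all $m_v$ facets associated with $v$ if $z_v=0$. Otherwise it lies in exactly two of them. Choose vertices of $Q$ above the two distinguished vertices of $P$. Every edge path between them contains $K^L$ vertices that are pairwise separated by at least $M\sigma/5$ facets. For large $M$ this number exceeds $\varepsilon n$, so no block contains two of these vertices. $\square$

Apply Lemma 4.1 to the family of all facets, and Lemma 4.3 with $K=\lfloor\varepsilon^{-1/9}\rfloor$. This gives our first result.

**Theorem 1.1 (Coarse Diameter).** *For all sufficiently small $\varepsilon>0$,*
$$\exp\left(c\,\frac{\log^2(1/\varepsilon)}{\log\log(1/\varepsilon)}\right)\le D(\varepsilon)\le\exp\left(C\log^2(1/\varepsilon)\right).$$

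## 5. Supports

The clock of Proposition 3.4 has far more coordinates than times. We now compose it with itself, so that each composition multiplies the length by $K^L$ and the number of coordinates by only $K^{17}$.

Fix that clock, with height $h$, and put
$$q=K^{17},\qquad\eta=(4K)^L\exp(-\sigma^2q/4).$$
Write $[q]=\{1,\dots,q\}$. A *position* is a tuple $p=(p_1,\dots,p_q)\in\Omega^q$, and positions carry the product measure. Let $V_s=\Omega^q\times[q]^s$.

**Lemma 5.1.** *For each $s\ge0$ there is a system on $V_s$ of length $K^{Ls}$ with the following structure. For each position $p$ and time $T$ there is an upward closed family $\mathcal U(p,T)$ of nonempty subsets of $V_s$. Every state $x$ feasible at time $T$ satisfies:*

**(P1)** *$\operatorname{top}x\notin\mathcal U(p,T')$ for all $p$ and all $T'\ne T$.*

**(P2)** *For all $p$ outside a set of measure at most $s\eta$, there is a state $x'\ge x$, feasible at $T$, that agrees with $x$ outside $\{p\}\times[q]^s$ and has $\operatorname{top}x'\in\mathcal U(p,T)$.*

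*Proof.* For $s=0$, take height $2$, one time and no rules. Let $\mathcal U(p,1)$ consist of the sets containing $p$.

Suppose that the system on $V_s$ has been built, with height $h_s$. Write the elements of $V_{s+1}$ as $(p,w,b)$, with $(p,w)\in V_s$ and $b\in[q]$. For a core $N$ and a set $Z\subseteq V_{s+1}$, let
$$Z^N=\big\{(p,w):\#\{b:p_b\in N,\ (p,w,b)\in Z\}\ge\sigma q/2\big\}.$$

The new height is $h+h_s$. A state $x$ determines a state $o$ of the clock and, for each core $N$, a state $e^N$ on $V_s$. They are defined by
$$o(\xi)=\min\big(h,\ \max\{x(p,w,b):p_b=\xi\}\big),\qquad\{e^N\ge r\}=(X_{h+r})^N.$$
These maps are admissible.

The new times are the pairs $(t,T)$ in lexicographic order, where $t$ is a time of the clock. We again call $t$ the phase. The rules are as follows.

- The state $o$ obeys the rules of the clock in force at $t$.
- The state $e^N$ obeys the rules of the system on $V_s$ during phase $t(N)$. Odd rules extend backward and even rules extend forward, as in (T1).
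- Before phase $t(N)$ we require $e^N=0$, and after it we require $e^N\le1$.

Put $Z\in\mathcal U(p,(t,T))$ if $Z^N\in\mathcal U(p,T)$ for some core $N$ with $t(N)=t$.

Let $x$ be feasible at $(t,T)$. We have $(\operatorname{top}x)^N=\operatorname{top}e^N$, and this set is empty unless $t(N)=t$. So (P1) follows by induction.

For (P2), apply (C2) to $o$, obtaining $N$ and $o'$. Call a position $p$ *good* if both of the following hold:

1. The set $I=\{b:p_b\in N\cap\operatorname{top}o'\}$ has at least $\sigma q/2$ elements.
2. For every other core $N'$ meeting $N$, fewer than $\sigma q/2$ indices $b$ have $p_b\in N'\cap\operatorname{top}o'$.

The expected count is at least $0.9\sigma q$ in the first condition and at most $0.1\sigma q$ in the second. By Hoeffding's inequality [Hoe], each of these at most $(4K)^L$ requirements fails with probability at most $\exp(-2(0.4\sigma)^2q)$. So the positions that are not good have measure at most $\eta$.

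Let $p$ be good and not exceptional for $e^N$ in (P2). The excluded positions have measure at most $(s+1)\eta$. Let $e'\ge e^N$ be the state given by induction. Set
$$x'(p,w,b)=\max\big(x(p,w,b),\ h+e'(p,w)\big)\qquad(w\in[q]^s,\ b\in I),$$
and leave all other entries unchanged.

The new value of $o$ is at most $o'$. By condition 1 and the inequality $e'\ge e^N$, the new value of $e^N$ is exactly $e'$.

If $N'$ is disjoint from $N$, then $e^{N'}$ is unchanged. Suppose instead that $N'\ne N$ meets $N$. Every entry $x'(p,w,b)>h$ has $p_b\in\operatorname{top}o'$. So by condition 2, $e^{N'}$ vanishes at the position $p$ both before and after the change, and it is again unchanged.

Thus $x'$ is feasible at $(t,T)$, and $(\operatorname{top}x')^N=\operatorname{top}e'\in\mathcal U(p,T)$. $\square$

**Theorem 1.2 (Supports).** *For all sufficiently large $n$ there is a convex polytope in $\mathbb R^n_{\ge0}$ with two vertices such that every edge path between them visits vertices with at least $n^{c\sqrt{\log\log n/\log\log\log n}}$ different supports.*

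*Proof.* Put $\Lambda=\log\log n$, and choose
$$K=\left\lfloor\exp\left(\tfrac13\sqrt{\Lambda\log\Lambda}\right)\right\rfloor,\qquad s=\left\lfloor\frac{\log n}{19\log K}\right\rfloor.$$
Then $L\sim\frac23\sqrt{\Lambda/\log\Lambda}$ and $L\log K\sim\frac29\Lambda$. For large $n$, Proposition 3.4 gives $q\log|\Omega|\le\sqrt{\log n}$. Since $q^s\le n^{17/19}$, we obtain $2|V_s|+1\le n$. Moreover $\sigma^2q\ge K$, so
$$s\eta\le(\log n)(4K)^L\exp(-K/4)<1.$$

Let $x$ be a maximal feasible state at time $T$ in the system of Lemma 5.1. By (P2) and maximality, $\operatorname{top}x\in\mathcal U(p,T)$ for some $p$. By (P1) and upward closure, $\operatorname{top}x$ is not contained in the top of any state feasible at another time. So the system is $(1/|V_s|)$-separated for the uniform measure.

Proposition 2.3 now gives a polytope in a nonnegative orthant of dimension at most $n$, which we embed in $\mathbb R^n_{\ge0}$. Every edge path between its two distinguished vertices visits at least $K^{Ls}\ge n^{L/20}$ different supports. $\square$

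**Remark 5.2.** Apply Lemma 4.1 to the $n$ coordinate faces, with $\varepsilon<1/n$. It shows that $n^{O(\log n)}$ supports always suffice, however many facets the polytope has.

## References

[BPS] D. Bayer, I. Peeva and B. Sturmfels, *Monomial resolutions*, Math. Res. Lett. 5 (1998).

[EHRR] F. Eisenbrand, N. Hähnle, A. Razborov and T. Rothvoß, *Diameter of polyhedra: limits of abstraction*, Math. Oper. Res. 35 (2010).

[GKY] Y. Gao, B. Krakoff and L. Yang, *Diameter and automorphisms of Gelfand-Tsetlin polytopes*, arXiv:1611.06983.

[Hoe] W. Hoeffding, *Probability inequalities for sums of bounded random variables*, J. Amer. Statist. Assoc. 58 (1963).

[KK] G. Kalai and D. Kleitman, *A quasi-polynomial bound for the diameter of graphs of polyhedra*, Bull. Amer. Math. Soc. 26 (1992).

[LGY] T. Liu, D. Ge and Y. Ye, *A curved-path refinement of the Kalai–Kleitman diameter bound*, arXiv:2609.33434.

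[San1] F. Santos, *A counterexample to the Hirsch conjecture*, Ann. of Math. 176 (2012).

[San2] F. Santos, *Recent progress on the combinatorial diameter of polytopes and simplicial complexes*, TOP 21 (2013).

[Suk] N. Sukegawa, *An asymptotically improved upper bound on the diameter of polyhedra*, Discrete Comput. Geom. 62 (2019).

[Tod] M. Todd, *An improved Kalai–Kleitman bound for the diameter of a polyhedron*, SIAM J. Discrete Math. 28 (2014).

[USO] *Finding the sink of an acyclic unique sink orientation takes superpolynomial time*, arXiv:2612.37748.
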